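\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\p}{\partial}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}

\title[Optimal transport between convex polygons]{A Schwarz--Christoffel formula for optimal transport between convex polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the optimal transport map between two convex polygons is obtained by integrating the solutions of a second order Fuchsian equation, whose monodromy is determined by the directions of the sides. For an arbitrary pair of triangles we determine the map completely, in terms of the Riemann map of an explicit hyperbolic polygon. In particular, we find exactly which vertices are sent to vertices.
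\end{abstract}

\maketitle

\section{Introduction}

Let $P,Q\subset\R^2$ be bounded convex domains of equal area. By Brenier's theorem \cite{Bre91}, the optimal map for the quadratic cost between their uniform measures is the gradient $T=\nabla u$ of a convex function. Caffarelli \cite{Caf92a,Caf92b} showed that $T$ is a homeomorphism between the closures, and that $u$ is a smooth solution of
\[
\det D^2u=1,\qquad \nabla u(P)=Q.
\]

Apart from affine maps, very few solutions of this problem are known explicitly, and polygons are the natural first case. The analogous question for conformal maps is answered by the Schwarz--Christoffel formula \cite{DT02}. For minimal surfaces spanning a polygon it is answered by the Fuchsian equations of Riemann, Weierstrass and Garnier, see \cite{Gar28,Des13}. In both settings, a problem for an unknown function becomes a problem for finitely many constants.

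For optimal transport, recent progress at corners has concerned regularity. Savin and Yu \cite{SY20} proved global $W^{2,p}$ estimates for all planar convex domains. Collins and Tong \cite{CT25} classified the pairs of planar cones which admit a homogeneous optimal map, and Collins, Firester and Tong \cite{CFT26} studied the regularity of $T$ in terms of the pair of tangent cones. These results are local, and do not say which pairs of cones occur for a given $P$ and $Q$. Complex variable methods have been applied to particular transport problems by Smith and Knott \cite{SK87}, and to one symmetric problem between polygons by Jonsson, McCleerey, Patram and Scott \cite{JMPS23}. As far as we know, no formula has been available for general polygons, or even for a general pair of triangles. The purpose of this paper is to give one.

We write $\HH$ for the upper half-plane, $\overline\HH$ for its closure in the Riemann sphere, and $J$ for the rotation of $\R^2$ by $\pi/2$. We identify the positive symmetric $2\times2$ matrices of determinant one with the hyperbolic plane $\HH$, by
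\[
M\mapsto\tau(M):=\frac{M_{12}+i}{M_{22}}.
\]

\begin{thm}\label{thmA}
Let $P$ and $Q$ be convex polygons of equal area, with $n$ and $m$ vertices. There is a holomorphic map $Z\colon\HH\to\C^2$, continuous on $\overline\HH$, such that
\begin{equation}\label{eq:param}
x=\re Z\quad\text{and}\quad y=J\im Z
\end{equation}
are homeomorphisms from $\overline\HH$ onto $\overline P$ and $\overline Q$, and $T(x(\zeta))=y(\zeta)$.

Let $\xi_1,\dots,\xi_n$ and $\eta_1,\dots,\eta_m$ be the points sent to the vertices of $P$ and of $Q$, which we may take to be finite, and put $\Delta=\prod_i(\zeta-\xi_i)\prod_j(\zeta-\eta_j)$. If $T$ is not affine, there are real polynomials $p\not\equiv0$ and $q$, with
\[
\deg p\le n+m-6,\qquad \deg q\le 2(n+m)-8,
\]
such that the components of $Z'$ are a basis of solutions of the Fuchsian equation
\begin{equation}\label{eq:ode}
p\Delta\,\varphi''+(p\Delta'-p'\Delta)\,\varphi'+q\,\varphi=0.
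\end{equation}
Moreover, $\tau(\zeta):=\tau(D^2u(x(\zeta)))$ is holomorphic, and
\begin{equation}\label{eq:SC}
Z=Z_0+\int\Big(\frac{i\,p}{\Delta\,\tau'}\Big)^{1/2}\,(1,-\tau)\,d\zeta .
\end{equation}
\end{thm}

The local exponents and the monodromy of \eqref{eq:ode} are computed in Section \ref{sec:boundary}. We also prove a converse (Proposition \ref{prop:converse}), so that finding $T$ is equivalent to finding finitely many real constants. As with the Schwarz--Christoffel formula, these must in general be computed numerically.

The isothermal coordinates behind \eqref{eq:param} are classical \cite{Lew37,Jor54}, and express the fact that the graph of $T$ is a minimal Lagrangian surface, cf.\ \cite{Wol97}. The main difficulty is at the boundary, where we do not know in advance which side of $P$ is sent to which side of $Q$. We use that the distance to each side is a positive harmonic function of $\zeta$. This lets us continue $Z$ across the boundary by a linear reflection, and it also selects the exponents at the vertices. The use of such coordinates together with reflections to isolate a logarithmic term, as in Proposition \ref{prop:unmatched}, appears in \cite{JMPS23}.

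For two triangles the polynomial $p$ is constant. This rigidity allows us to read off all the remaining data from $P$ and $Q$.

\begin{thm}\label{thmB}
Let $P$ and $Q$ be triangles of equal area, with counterclockwise edge vectors $e_i$ and $f_i$, $i\in\mathbb Z/3$. Choose the cyclic labelling of the $f_i$ which minimizes $\sum_ie_i\cdot f_i$. If two labellings attain the minimum, then $T$ is affine. Otherwise:
\begin{enumerate}
\item $T$ sends a nontrivial piece of the side $e_i$ into the side $f_j$ if and only if $j\ne i$ and $e_i\cdot f_j>0$.
\item $D^2u$ is a diffeomorphism from $P$ onto the convex hyperbolic polygon
\[
\cH=\{M : Me_i\in\R_{>0}f_{i+1}+\R_{>0}f_{i+2}\ \text{for all } i\}.
\]
It has one side for each pair $(i,j)$ in \textup{(1)}, on the geodesic $\{M: Me_i\parallel f_j\}$.
\item Let $\tau\colon\HH\to\cH$ be any Riemann map with finite prevertices. Let $\Delta$ be the monic polynomial with a root at each prevertex, simple if the two adjacent sides share the index $i$ or the index $j$, and double otherwise. Then $T$ is given by \eqref{eq:param} and \eqref{eq:SC}, with $p$ a real constant.
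\end{enumerate}
\end{thm}

The constants $p$ and $Z_0$ are fixed by the size and position of the triangles. Thus nothing has to be solved for beyond the Riemann map of a circular polygon with at most six sides.

The paper is organized as follows. In Section \ref{sec:coords} we construct $Z$ and prove the converse statement. In Section \ref{sec:boundary} we study $Z$ along the sides and at the vertices, and in Section \ref{sec:ode} we prove Theorem \ref{thmA}. Section \ref{sec:triangles} contains the proof of Theorem \ref{thmB}, and a hypergeometric formula for regular polygons.

\section{Isothermal Coordinates for the Brenier Map}\label{sec:coords}

Throughout, $P$ and $Q$ are open convex polygons of equal area. We use two facts about optimal transport. First, $T$ is the unique gradient of a convex function which pushes Lebesgue measure on $P$ to Lebesgue measure on $Q$ \cite{Bre91}. Second, $u$ is smooth in $P$, with $D^2u>0$ and $\det D^2u=1$, and $T$ extends to a homeomorphism $\overline P\to\overline Q$ \cite{Caf92a,Caf92b}.

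The dot product is extended bilinearly to $\C^2$. Note that $\det(v,Jv')=v\cdot v'$, and that
\begin{equation}\label{eq:gram}
(v_1\cdot v_1')(v_2\cdot v_2')-(v_1\cdot v_2')(v_2\cdot v_1')=\det(v_1,v_2)\det(v_1',v_2').
\end{equation}

\begin{prop}\label{prop:coords}
There is a holomorphic map $Z\colon\HH\to\C^2$, continuous on $\overline\HH$, such that the maps $x,y$ in \eqref{eq:param} are orientation preserving homeomorphisms onto $\overline P$ and $\overline Q$, are diffeomorphisms in the interior, and satisfy $y=T\circ x$.
\end{prop}

\begin{proof}
Identify $\R^2$ with $\C$, and consider the functions
\[
w=x+T(x),\qquad \tilde w=\overline{x-T(x)}
\]
of $x\in\overline P$. Since $T$ is monotone, $w$ is a homeomorphism from $\overline P$ onto the closure of a Jordan domain $D$. It has positive Jacobian in $P$.

Let $\mu$ and $1/\mu$ be the eigenvalues of $M=D^2u(x)$. The differential of $x-T(x)$ with respect to $w$ is $(I-M)(I+M)^{-1}$. This matrix is symmetric with eigenvalues $\pm(1-\mu)/(1+\mu)$, so it is complex antilinear. Hence $\tilde w$ is a holomorphic function of $w$, and
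\begin{equation}\label{eq:dil}
\Big|\frac{d\tilde w}{dw}\Big|=\frac{|1-\mu|}{1+\mu}.
\end{equation}
Now let $w=w(\zeta)$ be a Riemann map $\HH\to D$. It extends to a homeomorphism of the closures by Carath\'eodory's theorem. The map
\[
Z=\Big(\frac{w+\tilde w}2,\frac{w-\tilde w}{2i}\Big)=x-iJ\,T(x)
\]
has the required properties.
\end{proof}

Write $\zeta=s+it$ and $F=Z'$. The Cauchy--Riemann equations give
\begin{equation}\label{eq:CR}
F=x_s-iJy_s,\qquad x_t=Jy_s,\qquad y_t=Jx_s .
\end{equation}
In particular $F$ has no zeros in $\HH$.

\begin{lem}\label{lem:tau}
Let $M=D^2u(x(\zeta))$. Every complex multiple of $F(\zeta)$ has the form $v-iJMv$ with $v\in\R^2$, and $\tau(M)=-F_2/F_1$.
\end{lem}

\begin{proof}
We have $y_s=Mx_s$, so $F=x_s-iJMx_s$. Since $(JM)^2=-I$, the vectors $v-iJMv$ form the eigenspace of $JM$ for the eigenvalue $i$. The first row of $JMF=iF$ reads $-M_{12}F_1-M_{22}F_2=iF_1$.
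\end{proof}

Thus $\tau=-F_2/F_1$ is a holomorphic map $\HH\to\HH$, and it determines the Hessian by
\[
M=\frac1{\im\tau}\begin{pmatrix}|\tau|^2&\re\tau\\ \re\tau&1\end{pmatrix}.
\]
It follows that if $e\cdot f>0$, then $\{M:\det(Me,f)=0\}$ is a hyperbolic geodesic, and the sign of $\det(Me,f)$ distinguishes its two sides.

The next result shows that $Z$ can be recognized from its boundary values.

\begin{prop}\label{prop:converse}
Let $Z\colon\HH\to\C^2$ be holomorphic, and continuous on $\overline\HH$. Suppose that $x=\re Z$ and $y=J\im Z$ restrict to orientation preserving homeomorphisms from $\p\HH$ onto $\p P$ and $\p Q$. Then $y=T\circ x$, and $Z$ agrees with the map of Proposition \ref{prop:coords} up to an automorphism of $\HH$.
\end{prop}

\begin{proof}
By the Rad\'o--Kneser--Choquet theorem \cite[Chapter 3]{Dur04}, the harmonic extension of an orientation preserving homeomorphism onto a convex curve is a diffeomorphism onto the interior, with positive Jacobian. This applies to both $x$ and $y$. By \eqref{eq:CR}, both Jacobians equal $x_s\cdot y_s$.

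The differential $M$ of $y\circ x^{-1}$ therefore has determinant one. It sends $x_s$ to $y_s$ and $x_t$ to $y_t$, so by \eqref{eq:CR},
\[
x_s\cdot Mx_t=x_t\cdot Mx_s=0,\qquad x_s\cdot Mx_s=x_t\cdot Mx_t=x_s\cdot y_s>0.
\]
Hence $M$ is symmetric and positive. So $y\circ x^{-1}$ is the area preserving gradient of a convex function, and it equals $T$. Finally, $Z_1+iZ_2=x+T(x)$ is a Riemann map onto $D$.
\end{proof}

\section{Reflection in the Sides and Behaviour at the Vertices}\label{sec:boundary}

We call the points $\xi_i$ and $\eta_j$ \emph{corners}. A corner is \emph{matched} if it is sent to a vertex by both $x$ and $y$, that is, if it is a double root of $\Delta$. The corners cut $\p\HH$ into open \emph{arcs}. An arc has \emph{type} $(e,f)$ if $x$ and $y$ map it into the sides with counterclockwise edge vectors $e$ and $f$. We assume that $\infty$ lies on an arc, and use the coordinate $-1/\zeta$ there.

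\begin{prop}\label{prop:arc}
On an arc of type $(e,f)$ we have $e\cdot f>0$. The map $Z$ extends holomorphically across the arc, and along it
\begin{equation}\label{eq:arc}
F=a\,e-i\,b\,Jf,\qquad a,b>0 .
\end{equation}
Put $\lambda=b/a$. Then $M=D^2u$ satisfies $Me=\lambda f$ on the arc. Near the arc, $\det(Me,f)$ has the sign of the imaginary part of the holomorphic extension of $\lambda$.
\end{prop}

\begin{proof}
The holomorphic functions $iJe\cdot Z$ and $f\cdot Z$ have imaginary parts $Je\cdot x$ and $Jf\cdot y$. Since $Je$ and $Jf$ are inward normals, these are constant on the arc and strictly larger in $\HH$. By Schwarz reflection and Hopf's lemma, both functions extend across the arc, where
\begin{equation}\label{eq:hopf}
iJe\cdot F>0,\qquad f\cdot F>0.
\end{equation}
If $e\cdot f=0$, then $Je$ is a real multiple of $f$, and these inequalities are incompatible. So $Je$ and $f$ form a basis, and $Z$ extends.

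On the arc, $x_s=ae$ and $y_s=bf$ with $a,b\ge0$. Now \eqref{eq:hopf} says that $b\,(e\cdot f)>0$ and $a\,(e\cdot f)>0$, which gives \eqref{eq:arc}.

Near the arc, $F$ is a multiple of $e-i\lambda Jf$. By Lemma \ref{lem:tau},
\[
M\big(e+(\im\lambda)Jf\big)=(\re\lambda)f .
\]
Hence $\det(Me,f)=(\im\lambda)\,Jf\cdot MJf$, which proves the last assertions.
\end{proof}

Let $R(e,f)$ be the real linear involution which fixes $e$ and reverses $Jf$. By \eqref{eq:arc}, the continuation of $F$ across the arc satisfies
\[
\overline{F(\bar\zeta)}=R(e,f)F(\zeta).
\]
So the monodromy of $F$ around a corner is the product of the reflections belonging to the two adjacent arcs.

For the rest of this section we place a corner at $\zeta=0$. The arcs to its left and right have types $(e_-,f_-)$ and $(e_+,f_+)$, and we write $Y=Z-Z(0)$. Integrating \eqref{eq:arc} gives
\begin{equation}\label{eq:Y}
Y\in\R e_\pm+i\R Jf_\pm\quad\text{for small }\pm\zeta>0.
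\end{equation}
Powers and logarithms of $\zeta$ are taken to be real for $\zeta>0$. We will repeatedly use that a function which is continuous up to the punctured real axis, is real there, and is $o(1/|\zeta|)$, extends holomorphically across $0$.

\begin{prop}\label{prop:unmatched}
At an unmatched corner, there are linear coordinates on $\C^2$ in which
\begin{equation}\label{eq:log0}
F=(k_1,\ k_1\log\zeta+k_2),
\end{equation}
with $k_1,k_2$ holomorphic at $0$ and $k_1(0)\neq0$. As $\zeta\to0$, the function $\tau$ tends to a point of $\p\HH$. Along both adjacent arcs, $\lambda\to\infty$ at a vertex of $P$, and $\lambda\to0$ at a vertex of $Q$.
\end{prop}

\begin{proof}
Replacing $T$ by $T^{-1}$ replaces $Z$ by $-iJZ$ and $\lambda$ by $1/\lambda$. So we may assume that the vertex belongs to $P$, and write $f=f_-=f_+$. Put $U=f\cdot Y$ and $V=Jf\cdot Y$.

The function $U$ is real on both arcs, and has positive imaginary part in $\HH$. It is therefore holomorphic at $0$, with $U(0)=0$ and $U'(0)>0$. By \eqref{eq:Y}, on the two arcs we have
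\[
\re V=c_\pm U,\qquad c_\pm=\frac{Jf\cdot e_\pm}{f\cdot e_\pm}.
\]
Here $c_+\ne c_-$, since $e_+$ and $e_-$ are not parallel. With $c=(c_+-c_-)/\pi$, the function $V-(c_++ic\log\zeta)U$ is purely imaginary on both arcs and tends to zero. So it is holomorphic at $0$, and
\[
V'/U'=ic\log\zeta+(\text{holomorphic}).
\]
This gives \eqref{eq:log0}. As $V'/U'$ is a real M\"obius transform of $\tau$, it also shows that $\tau$ tends to a point of $\p\HH$. On the arcs, $\im(V'/U')=-\lambda|f|^2/(e_\pm\cdot f)$, so $\lambda\to\infty$.
\end{proof}

At a matched corner we set
\[
\alpha=\frac{e_-\cdot f_+}{e_-\cdot f_-},\qquad\beta=\frac{e_+\cdot f_-}{e_+\cdot f_+}.
\]
Both polygons turn to the left, so $\alpha\beta<1$ by \eqref{eq:gram}. The cases below correspond to pairs of tangent cones considered in \cite{CT25,CFT26}; we need the exact form of $F$ in each of them.

\begin{prop}\label{prop:matched}
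At a matched corner we have $\alpha\beta\ge0$. Define $\rho\in(0,1)$ by $\cos\pi\rho=-\sgn(\alpha+\beta)\sqrt{\alpha\beta}$. In suitable linear coordinates on $\C^2$, one of the following holds, with $k_1,k_2$ holomorphic at $0$ and $k_1(0)\ne0$.
\begin{enumerate}
\item If $\alpha\beta>0$ or $\alpha=\beta=0$, then
\begin{equation}\label{eq:power}
F=(\zeta^{\rho-1}k_1,\ \zeta^{-\rho}k_2).
\end{equation}
Here $k_1,k_2$ are real on $\R$, and $k_2(0)=0$ if $\rho>1/2$. If $\rho<1/2$, then $\tau$ has a limit in $\HH$.
\item If exactly one of $\alpha,\beta$ vanishes, then the other is negative,
\begin{equation}\label{eq:loghalf}
F=\zeta^{-1/2}(k_1,\ k_1\log\zeta+k_2),
\end{equation}
and $\tau$ tends to a point of $\p\HH$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $U=f_-\cdot Y$ and $V=f_+\cdot Y$. These are linear coordinates, and both have positive imaginary part in $\HH$. By \eqref{eq:Y},
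\begin{equation}\label{eq:UV}
\begin{aligned}
\im U&=0,&\re V&=\alpha U&&\text{for }\zeta<0,\\
\im V&=0,&\re U&=\beta V&&\text{for }\zeta>0.
\end{aligned}
\end{equation}
For small $\zeta>0$ we have $V>0$ by \eqref{eq:hopf}, and $\im U>0$ because $y$ has left the side $f_-$. Harnack's inequality gives
\begin{equation}\label{eq:harnack}
\im V(it)\ge ct\quad\text{for small }t>0,
\end{equation}
with $c>0$.

Suppose that $\alpha\beta<0$. By \eqref{eq:UV}, the monodromy of $(U,V)$ has determinant $1$ and trace $4\alpha\beta-2<-2$. Since $Y$ is bounded, it follows that
\[
V=\zeta^{1/2}\big(\zeta^{i\kappa}h_1+\zeta^{-i\kappa}h_2\big),
\]
with $\kappa>0$ and $h_1,h_2$ meromorphic at $0$. For $\zeta>0$, the leading term is a power of $\zeta$ times a nonzero periodic function of $\log\zeta$ with mean zero. This contradicts $V>0$.

In case (1), put $\theta=\pi\rho$. After multiplying $f_-$ by a positive number, we may assume that $\alpha=\beta=-\cos\theta$. Define $G_1,G_2$ by
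\[
V=G_1+G_2,\qquad U=-e^{-i\theta}G_1-e^{i\theta}G_2 .
\]
Then \eqref{eq:UV} says that $G_1$ and $G_2$ are real for $\zeta>0$, while $e^{-i\theta}G_1$ and $e^{i\theta}G_2$ are real for $\zeta<0$. Hence
\[
G_1=\zeta^\rho h_1,\qquad G_2=\zeta^{1-\rho}h_2,
\]
with $h_1,h_2$ holomorphic at $0$ and real on $\R$.

For $\zeta>0$ we have $G_1+G_2=V>0$ and $(G_1-G_2)\sin\theta=\im U>0$, so $|G_2|<G_1$. If $h_1(0)$ were zero, we would get $V=O(|\zeta|^{1+\rho})$, contradicting \eqref{eq:harnack}. So $h_1(0)\ne0$. The same inequality forces $h_2(0)=0$ when $\rho>1/2$. Differentiating gives \eqref{eq:power}. If $\rho<1/2$, then $U'/V'\to-e^{-i\theta}$. This limit is not real, so $\tau$ has a limit in $\HH$.

In case (2), replacing $(U,V)$ by $\big(-\overline{V(-\bar\zeta)},-\overline{U(-\bar\zeta)}\big)$ exchanges $\alpha$ and $\beta$, so we may assume $\alpha=0$. By \eqref{eq:UV}, $V=\zeta^{1/2}h_1$ with $h_1$ holomorphic at $0$, and $h_1(0)>0$ by \eqref{eq:harnack}. The function $U-\beta(1+\frac i\pi\log\zeta)V$ is imaginary for $\zeta>0$ and real for $\zeta<0$. Therefore
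\[
U=\beta\Big(1+\frac i\pi\log\zeta\Big)V+i\zeta^{1/2}h_2,
\]
with $h_2$ holomorphic at $0$. The condition $\im U>0$ for small $\zeta>0$ forces $\beta<0$. Differentiating gives \eqref{eq:loghalf}, and shows that $U'/V'\to\infty$.
\end{proof}

\section{The Fuchsian Equation}\label{sec:ode}

Since the monodromy of $F$ has determinant one, the Wronskians
\[
\cW=\det(F,F'),\qquad\cV=\det(F',F'')
\]
are single valued. The form $\cW\,d\zeta^3$ is a multiple of the cubic form of special K\"ahler geometry \cite{Fre99}. We now show that it is rational.

\begin{proof}[Proof of Theorem \ref{thmA}]
The first assertion is Proposition \ref{prop:coords}, and $\tau$ is holomorphic by Lemma \ref{lem:tau}.

By \eqref{eq:arc}, $\cW$ and $\cV$ are purely imaginary on every arc. They therefore extend by reflection to the complement of the corners in $\C$. By \eqref{eq:log0}, they have poles of order at most $1$ and $2$, respectively, at an unmatched corner. By \eqref{eq:power} and \eqref{eq:loghalf}, they have poles of order at most $2$ and $4$ at a matched corner. In each case the logarithms cancel.

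At infinity $Z$ is holomorphic, so $F=\zeta^{-2}v_0+\zeta^{-3}v_1+\cdots$. This gives $\cW=O(\zeta^{-6})$ and $\cV=O(\zeta^{-8})$. Consequently
\begin{equation}\label{eq:WV}
\cW=-\frac{ip}{\Delta},\qquad\cV=-\frac{iq}{\Delta^2},
\end{equation}
for real polynomials $p$ and $q$ of degrees at most $n+m-6$ and $2(n+m)-8$.

From $F=F_1\cdot(1,-\tau)$ we get $\cW=-F_1^2\tau'$. So $p\equiv0$ exactly when $D^2u$ is constant, that is, when $T$ is affine. Otherwise $F_1^2=ip/(\Delta\tau')$, which is \eqref{eq:SC}.

In this case $F_1$ and $F_2$ are linearly independent, and both solve $\cW\varphi''-\cW'\varphi'+\cV\varphi=0$. By \eqref{eq:WV}, this is \eqref{eq:ode}. Its solutions have moderate growth at the corners, and continue holomorphically to all other points of the sphere. So the equation is Fuchsian, and the roots of $p$ which are not corners are apparent singularities.
\end{proof}

\begin{cor}
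The potential $u$ is real analytic up to $\p P$ away from at most $n+m$ points. If $T$ is not affine, then $D^3u$ vanishes at no more than $(n+m-6)/2$ points of $P$.
\end{cor}

\begin{proof}
On an arc, $x$ and $y$ are real analytic with Jacobian $ab\,(e\cdot f)>0$. The zeros of $D^3u$ in $P$ are the zeros of $\tau'$, which are the roots of the real polynomial $p$ in $\HH$.
\end{proof}

We can now state the parameter problem. The unknowns are the points $\xi_i,\eta_j$, the coefficients of $p$ and $q$, and the values of $Z,F,F'$ at one point. We ask that:
\begin{itemize}
\item $F$ is holomorphic in $\HH$ and across the arcs, and satisfies \eqref{eq:arc};
\item $Z$ is continuous at the corners, and $x(\xi_i)$ and $y(\eta_j)$ are the vertices of $P$ and $Q$ in counterclockwise order.
\end{itemize}
Since \eqref{eq:ode} has real coefficients, the condition $F\in\R e+i\R Jf$ need only be imposed on $F$ and $F'$ at one ordinary point of each arc. When $T$ is not affine, Theorem \ref{thmA} shows that this problem has a solution. Proposition \ref{prop:converse} shows that every solution gives $T$, and that $Z$ is unique up to an automorphism of $\HH$.

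\section{Triangles and Regular Polygons}\label{sec:triangles}

\subsection{The image of the Hessian}

Let $P$ and $Q$ be triangles, and assume until the proof of Theorem \ref{thmB} that $T$ is not affine. Then $p$ is a nonzero constant. So $\cW\,d\zeta^3$ has no zeros on the sphere, and has a double pole at each matched corner.

\begin{lem}\label{lem:embed}
At every matched corner, $\alpha\le0$ and $\beta\le0$. The function $\tau$ maps $\HH$ conformally onto the interior of a convex hyperbolic polygon, with one side for each arc.
\end{lem}

\begin{proof}
In case (1) of Proposition \ref{prop:matched}, the coefficient of $\zeta^{-2}$ in $\cW$ is a nonzero multiple of $(1-2\rho)k_1(0)k_2(0)$. Hence $\rho<1/2$ and $k_2(0)\ne0$. In particular $\alpha,\beta<0$. Moreover, $\tau$ is a M\"obius transform of $\zeta^{1-2\rho}k_2/k_1$. So it maps a half-neighbourhood of the corner homeomorphically onto a sector of angle $\pi(1-2\rho)<\pi$, with vertex in $\HH$. In case (2) the signs of $\alpha$ and $\beta$ are already known.

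At the corners in case (2), and at the unmatched corners, $\tau$ tends to $\p\HH$. Let $\Sigma$ be $\overline\HH$ with these corners removed. Since $\cW\,d\zeta^3$ has no zeros, $\tau$ is unramified in $\HH$ and along the arcs. By Proposition \ref{prop:arc}, it maps each arc into a geodesic. Thus $\tau$ maps a neighbourhood of each point of $\Sigma$ homeomorphically onto a disc, a half-disc, or a convex sector.

Give $\Sigma$ the pulled back hyperbolic length metric. It is locally compact, and it is complete because $\tau$ leaves every compact set at the removed points. So any two points are joined by a shortest path. As the local models are convex, $\tau$ maps this path onto a geodesic segment of the same length. Hence $\tau$ is an isometric embedding with closed convex image.
\end{proof}

By \eqref{eq:arc} and \eqref{eq:WV}, on an arc of type $(e,f)$ we have
\begin{equation}\label{eq:sign}
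p/\Delta=a^2(e\cdot f)\,\lambda' .
\end{equation}
So $\lambda$ is strictly monotone on each arc, and we call the arc \emph{ascending} or \emph{descending} accordingly. This behaviour is reversed at an unmatched corner, and preserved at a matched one. By Proposition \ref{prop:unmatched}, an unmatched corner at the end of an ascending arc is a vertex of $P$, and one at the end of a descending arc is a vertex of $Q$.

It is convenient to insert a \emph{degenerate arc} at each matched corner. Between two ascending arcs we insert a descending arc of type $(e_+,f_-)$. Between two descending arcs we insert an ascending arc of type $(e_-,f_+)$. There are now exactly six arcs, alternately descending and ascending. The side of $P$ changes at the end of each ascending arc, and the side of $Q$ changes at the end of each descending arc. After a cyclic relabelling of the $f_j$, we therefore have:
\begin{equation}\label{eq:word}
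\begin{gathered}
\text{the side $e_i$ consists of a descending arc of type $(e_i,f_{i+1})$,}\\
\text{followed by an ascending arc of type $(e_i,f_{i+2})$.}
\end{gathered}
\end{equation}
No two consecutive arcs are degenerate. By Proposition \ref{prop:arc} and Lemma \ref{lem:embed},
\begin{equation}\label{eq:deg}
\text{an arc of type $(e,f)$ is nondegenerate if and only if $e\cdot f>0$.}
\end{equation}

\begin{lem}\label{lem:image}
With the labelling \eqref{eq:word}, we have $D^2u(P)=\cH$.
\end{lem}

\begin{proof}
The set $\cH$ is defined by the six inequalities
\[
\det(Me_i,f_{i+1})<0<\det(Me_i,f_{i+2}),
\]
one for each arc. By Lemma \ref{lem:embed}, $D^2u(P)$ is the intersection of the open half-planes bounded by its sides. Near a nondegenerate arc, $\im\lambda$ has the sign of $\lambda'$. So by Proposition \ref{prop:arc}, these half-planes are given by the inequalities belonging to the nondegenerate arcs. It remains to show that the other inequalities also hold on $D^2u(P)$.

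Consider a degenerate descending arc, of type $(e_+,f_-)$. On $D^2u(P)$ we know that $\det(Me_+,f_+)>0$. Suppose that $Me_+=\kappa f_-$ at some point. If $\kappa>0$, then $e_+\cdot f_->0$, contradicting \eqref{eq:deg}. If $\kappa<0$, then $\det(Me_+,f_+)=\kappa\det(f_-,f_+)<0$, which is also impossible. So $\det(Me_+,f_-)$ has constant sign. Near the arc of type $(e_+,f_+)$, this is the sign of $\det(f_+,f_-)$, which is negative as required.

A degenerate ascending arc, of type $(e_-,f_+)$, is treated in the same way, starting from $\det(Me_-,f_-)<0$.
\end{proof}

\subsection{The choice of labelling}

Define
\[
d_i=e_i\cdot f_i,\qquad g_i=e_i\cdot f_{i+1},\qquad h_i=e_i\cdot f_{i+2},
\]
and let $t_0,t_1,t_2$ be the sums of the $d_i$, the $g_i$ and the $h_i$. Since $\sum e_i=\sum f_i=0$,
\begin{equation}\label{eq:rows}
d_i+g_i+h_i=0,\qquad g_i+d_{i+1}+h_{i+2}=0.
\end{equation}
These relations imply that $g_{i+1}-d_i$ and $h_i-d_{i+1}$ are independent of $i$. So for every $i$,
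\begin{equation}\label{eq:diff}
t_1-t_0=3(g_{i+1}-d_i),\qquad t_2-t_0=3(h_i-d_{i+1}).
\end{equation}

\begin{lem}\label{lem:label}
With the labelling \eqref{eq:word}, we have $t_0<t_1$ and $t_0<t_2$.
\end{lem}

\begin{proof}
Suppose first that no descending arc is degenerate, so that all $g_i>0$. If the ascending arc on $e_i$ is degenerate, then $d_{i+1}\le0$ by Lemma \ref{lem:embed}. If it is not, then $d_i=-g_i-h_i<0$. In either case some $d_j$ is nonpositive, and \eqref{eq:diff} gives $t_0<t_1$.

For the second inequality, let $G\colon\p P\to\p Q$ map each side $e_i$ affinely onto $f_{i+1}$. Parametrize the side $e_i$ by $\sigma\in[0,1]$, and let $w_i$ be the vertex of $Q$ between $f_{i+1}$ and $f_{i+2}$. Then $G=w_i-(1-\sigma)f_{i+1}$.

On the descending arc, $0<\sigma<\sigma_i$, we have $T=w_i-r(\sigma)f_{i+1}$ with $r'=-\lambda$. So $r$ is strictly convex, with $r(0)\le1$ and $r(\sigma_i)=0$. Hence $r(\sigma)<1-\sigma$, and $e_i\cdot(T-G)>0$. On the ascending arc, if it is nondegenerate, $T-G$ is a positive combination of $f_{i+1}$ and $f_{i+2}$, and $g_i,h_i>0$. So $e_i\cdot(T-G)>0$ there as well.

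Since $T$ is a gradient, $\oint_{\p P}T\cdot dx=0$. Also, $w_i$ differs from the centroid of $Q$ by $(f_{i+1}-f_{i+2})/3$. Therefore
\[
0>\oint_{\p P}G\cdot dx=\sum_ie_i\cdot\big(w_i-\tfrac12f_{i+1}\big)=\frac{t_1-t_2}3-\frac{t_1}2=\frac{t_0-t_2}6,
\]
where we used $t_0+t_1+t_2=0$.

The case where no ascending arc is degenerate follows by reflecting the plane. This exchanges ascending and descending arcs, as well as $t_1$ and $t_2$.

Finally, suppose that the ascending arc on $e_i$ and some descending arc are both degenerate. Consecutive arcs cannot both be degenerate, so this descending arc lies on $e_{i+2}$, and $g_i,g_{i+1},h_{i+1},h_{i+2}$ are positive. By \eqref{eq:rows},
\[
\delta:=-d_{i+1}=g_{i+1}+h_{i+1}=g_i+h_{i+2},
\]
so each of these four numbers is less than $\delta$. Apply \eqref{eq:gram} to $(e_i,e_{i+1})$ and $(f_{i+1},f_{i+2})$, and then to $(e_{i+1},e_{i+2})$ and $(f_i,f_{i+1})$. This gives
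\[
g_ig_{i+1}+\delta h_i>0,\qquad h_{i+1}h_{i+2}+\delta g_{i+2}>0.
\]
Hence $h_i+\delta>0$ and $g_{i+2}+\delta>0$. By \eqref{eq:diff}, these are the desired inequalities.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
If $T$ is affine, label the sides so that $f_i=Me_i$, where $M=D^2u$. Then $t_0>0$ and $t_1=t_2=-t_0/2$, so two labellings attain the minimum. If $T$ is not affine, Lemma \ref{lem:label} shows that the minimizing labelling is unique and is the one in \eqref{eq:word}.

In the latter case, (1) follows from \eqref{eq:word} and \eqref{eq:deg}, and (2) from Lemmas \ref{lem:embed} and \ref{lem:image}. For (3), any two Riemann maps onto $\cH$ differ by an automorphism of $\HH$, so we may take the given one to be the function $\tau$ of Theorem \ref{thmA}. A corner is matched exactly when both $i$ and $j$ change across it. So $\Delta$ is the polynomial described in the statement, and \eqref{eq:SC} applies.
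\end{proof}

By \eqref{eq:sign}, the sign of $p$ is such that $p/\Delta>0$ on the arcs of type $(e_i,f_{i+2})$ and $p/\Delta<0$ on the others. This determines the integrand of \eqref{eq:SC} up to a real factor, which is fixed by one edge vector of $P$.

\subsection{Regular polygons}

Symmetry can also determine the parameters. We give one example, again identifying $\R^2$ with $\C$.

\begin{prop}
Let $P$ be the regular $n$-gon centred at $0$ with a vertex at $1$, and let $Q=e^{i\pi/n}P$. On the unit disc, define
\begin{align*}
\Phi(z)&=\int_0^z{}_2F_1\big(\tfrac1n,\tfrac12;\tfrac12+\tfrac1n;\xi^{2n}\big)\,d\xi,\\
\Psi(z)&=\frac{\Gamma(\frac12+\frac1n)\,\Gamma(1-\frac1n)}{\Gamma(\frac1n)\,\Gamma(\frac32-\frac1n)}\int_0^z\xi^{n-2}\,{}_2F_1\big(\tfrac12,1-\tfrac1n;\tfrac32-\tfrac1n;\xi^{2n}\big)\,d\xi .
\end{align*}
Then $T$ sends $C(\Phi+\overline\Psi)$ to $C(\Phi-\overline\Psi)$, where $C=1/(\Phi(1)+\Psi(1))$.
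\end{prop}

\begin{proof}
Put $r=e^{i\pi/n}$. By uniqueness, the graph of $T$ is invariant under $(x,y)\mapsto(\bar x,\bar y)$ and $(x,y)\mapsto(ry,rx)$. The second map sends $(w,\tilde w)$ to $(rw,r^{n-1}\tilde w)$. Let $w(z)$ be the Riemann map from the unit disc onto $D$ with $w(0)=0$ and $w'(0)>0$. Then
\[
w'=A(z^{2n}),\qquad\tilde w'=z^{n-2}B(z^{2n}),
\]
where $A$ and $B$ are holomorphic and real on $(-1,1)$.

The map $T$ is increasing along the real axis, so it sends the vertex $1$ to the midpoint $\cos(\pi/n)$ of a side of $Q$. Hence $T$ is not affine, the corners are the $2n$-th roots of unity, and all of them are unmatched.

By Theorem \ref{thmA}, transferred to the disc, $w'$ and $\tilde w'$ span the solutions of a Fuchsian equation. The cubic differential $\cW\,dz^3$ has $2n-6$ zeros. It vanishes to order at least $n-3$ at $0$, and by reflection also at $\infty$. So these orders are exact and there are no other zeros. The exponents are thus $(0,n-2)$ at $0$, $(2,n)$ at $\infty$, and $(0,0)$ at the corners.

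The equation is invariant under $z\mapsto rz$. In the variable $z^{2n}$ it has three singular points $0,1,\infty$, with exponents $(0,\frac12-\frac1n)$, $(0,0)$ and $(\frac1n,\frac12)$. It is therefore hypergeometric, and $A$ and $B$ are multiples of the two functions in the statement.

By \eqref{eq:dil} and Proposition \ref{prop:unmatched}, $|\tilde w'/w'|\to1$ as $z\to1$. Also $\tilde w(1)=1-\cos(\pi/n)>0$, so $B$ is positive on $(0,1)$. Gauss's asymptotic formula
\[
{}_2F_1(a,b;a+b;X)\sim\frac{\Gamma(a+b)}{\Gamma(a)\Gamma(b)}\log\frac1{1-X},\qquad X\to1,
\]
now determines the ratio $B(0)/A(0)$, and shows that $(w,\tilde w)$ is a positive multiple of $(\Phi,\Psi)$. The multiple is fixed by $x(1)=1$.
\end{proof}

\end{document}
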